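\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}
\numberwithin{equation}{section}

\newcommand{\nc}{\newcommand}
\nc{\on}{\operatorname}
\nc{\ssec}{\subsection}
\nc{\wh}{\widehat}
\nc{\pa}{\partial}
\nc{\C}{\mathbb C}\nc{\Z}{\mathbb Z}\nc{\BV}{\mathbb V}\nc{\BL}{\mathbb L}
\nc{\fg}{\mathfrak g}\nc{\fh}{\mathfrak h}\nc{\fm}{\mathfrak m}
\nc{\fn}{\mathfrak n}\nc{\fa}{\mathfrak a}\nc{\fq}{\mathfrak q}
\nc{\fl}{\mathfrak l}\nc{\fj}{\mathfrak j}\nc{\fk}{\mathfrak k}
\nc{\fz}{\mathfrak z}\nc{\fp}{\mathfrak p}\nc{\fZ}{\mathfrak Z}
\nc{\fL}{\mathfrak L}\nc{\fV}{\mathfrak V}
\nc{\CA}{\mathcal A}\nc{\CC}{\mathcal C}\nc{\CE}{\mathcal E}
\nc{\CG}{\mathcal G}\nc{\CL}{\mathcal L}\nc{\CM}{\mathcal M}
\nc{\CN}{\mathcal N}\nc{\CO}{\mathcal O}\nc{\CS}{\mathcal S}
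\nc{\CT}{\mathcal T}\nc{\CU}{\mathcal U}\nc{\CV}{\mathcal V}
\nc{\CW}{\mathcal W}\nc{\D}{\mathcal D}
\nc{\sD}{\mathsf D}\nc{\sF}{\mathsf F}\nc{\sU}{\mathsf U}
\nc{\cG}{\check G}\nc{\cM}{\check M}\nc{\cm}{\check\fm}\nc{\cth}{\check\theta}
\nc{\Op}{\on{Op}}\nc{\tOp}{\Op^{\on{tame}}}\nc{\QCoh}{\on{QCoh}}
\nc{\Spec}{\on{Spec}}\nc{\Hom}{\on{Hom}}\nc{\End}{\on{End}}
\nc{\Ind}{\on{Ind}}\nc{\ad}{\on{ad}}\nc{\tr}{\on{tr}}\nc{\ch}{\on{ch}}
\nc{\can}{V_{\on{can}}}
\nc{\hg}{\wh\fg_{\on{crit}}}\nc{\gmod}{\hg\on{-mod}}
\nc{\pt}{(\!(t)\!)}\nc{\pu}{(\!(u)\!)}

\begin{document}

\title{Local geometric Langlands correspondence: the semisimple case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Frenkel and Gaitsgory identified the category of spherical modules of
critical level over an affine Kac--Moody algebra with the category of
quasi-coherent sheaves on the ind-scheme of unramified opers. We extend this
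result from the trivial local system to every semisimple local system
$\sigma$ on the punctured disc, with no restriction on its ramification or on
the type of the group. We define $\sigma$-spherical modules by an
integrability condition and a condition on highest weights, and prove that
they are equivalent to quasi-coherent sheaves on the ind-scheme of opers with
underlying local system $\sigma$.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a simple, simply connected complex algebraic group and $\cG$ its
Langlands dual. By the theorem of Feigin and Frenkel \cite{FF,F}, the center
$\fZ_\fg$ of the category $\gmod$ of discrete modules of critical level is the
algebra of functions on the ind-scheme $\Op(\D^\times)$ of $\cG$-opers on the
punctured disc. The local geometric Langlands correspondence of Frenkel and
Gaitsgory \cite{FG2} predicts that the part of $\gmod$ lying over an oper
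depends only on its underlying local system.

For a local system $\sigma$, let $\Op^\sigma$ be the functor whose $A$-points
are the opers over $A\pt$ that become isomorphic to $\sigma$ after a
faithfully flat extension of $A$. We look for a category of modules, defined
by integrability and weight conditions, that is equivalent to
$\QCoh(\Op^\sigma)$. Quasi-coherent sheaves on an ind-affine ind-scheme are
understood as discrete modules over its topological algebra of functions.

\ssec{The spherical and Iwahori cases}

For trivial $\sigma$ the answer is the main theorem of \cite{FG}:
\begin{equation}\label{old}
\gmod^{G[[t]]}\simeq\QCoh(\Op^{\on{unr}}).
\end{equation}
It was upgraded to an equivalence of factorization categories in \cite{ABC}.
Iwahori-integrable modules were described in \cite{FG3} and, in factorization
form, by Nam \cite{Nam}. Raskin and Yang \cite{RY} described all modules with
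regular central character. These results concern regular singularities with
unipotent monodromy.

\ssec{Irregular singularities}

In the wild case, the results known to us concern central supports and
particular modules. Supports were studied in \cite{FFT,Kam}, and Yang
\cite{Ya1} matched the depth filtration on $\gmod$ with the slope filtration
on opers. Yi \cite{Yi} formulated a conjectural correspondence for the
supercuspidal types of Yu \cite{Yu} and proved it for irreducible isoclinic
connections. For irregular types without fractional powers of $t$, induced
modules were compared with Wakimoto modules in \cite{Fe,Kam,IM}. A reduction of
categorical representations of loop groups to twisted Levi subgroups is
announced in \cite{Ya2}. We know of no earlier analogue of \eqref{old} for an
irregular $\sigma$ and non-abelian $G$.

\ssec{The main result}

Call $\sigma$ {\em semisimple} if it reduces to a maximal torus after
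adjoining a root of $t$. Equivalently, its formal monodromy is semisimple. All
irreducible local systems are semisimple.

To the irregular type of $\sigma$ we attach, in Sect.~\ref{cats}, a
pro-nilpotent open subalgebra $\fj\subset\fg\pt$ with a character $\psi$, a
toral subalgebra $\fh_0$ normalizing them, and a weight $\varrho\in\fh_0^*$.
The formal monodromy then gives a set $\Lambda^+_\sigma\subset\fh_0^*$
(Sect.~\ref{decomp}). A {\em singular vector} is an eigenvector of $\fh_0$ on
which $\fj$ acts by $\psi$. We call $\CM\in\gmod$ {\em $\sigma$-spherical} if
\begin{itemize}
\item $\fh_0$ acts semisimply, and the action of $\fj$ twisted by $-\psi$ is
locally nilpotent;
\item every singular vector in every subquotient of $\CM$ has weight in
$\Lambda_\sigma^+-\varrho$.
\end{itemize}

\medskip
\noindent{\bf Main Theorem.} {\em Let $\sigma$ be any semisimple $\cG$-local
system on $\D^\times$. Then $\Op^\sigma$ is a disjoint union of formal schemes
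indexed by $\Lambda_\sigma^+$, and there is a $\fZ_\fg$-linear equivalence
between the category of $\sigma$-spherical modules and $\QCoh(\Op^\sigma)$.}
\medskip

For trivial $\sigma$, the $\sigma$-spherical modules are the
$G[[t]]$-integrable ones, and we get a new proof of \eqref{old}.

\ssec{Some corollaries}

The $\sigma$-spherical modules with central character $\chi$ form a copy of
the category of vector spaces if $\chi\in\Op^\sigma(\C)$, and vanish
otherwise. So the predicted independence of the oper holds for this
subcategory.

In many cases $\sigma$-spherical modules are simply Harish-Chandra modules
for a compact open subgroup with a character (Corollary~\ref{HC}). This is so
whenever the irregular type is regular, whether or not it is isoclinic. In
particular, the scheme-theoretic support of such a Harish-Chandra category is
exactly $\Op^\sigma$.

We do not describe the entire category over $\chi$, and we do not treat
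monodromy with a non-trivial unipotent part. Our functor is not defined by
Drinfeld--Sokolov reduction, and for trivial $\sigma$ we do not compare it
with the functor of \cite{FG}. The definition of $\Lambda^+_\sigma$ involves a
lift $\cth$ of a Weyl group element, which we construct but give no closed
formula for.

\ssec{Structure of the proof}

In Sect.~2 we reduce to modules of depth zero over a twisted affine algebra.
The reduction is a Darboux theorem for chiral algebras, modeled on Yu's
construction \cite{Yu} and Losev's decomposition theorem \cite{Lo}. Wakimoto
modules give it on a ramified cover of the disc, and an averaging argument
descends it. In Sect.~3 we describe $\Op^\sigma$.

In Sect.~4 we treat depth zero. We first extend the results of \cite{Ar,FG4}
on Weyl modules to twisted algebras and non-integral weights. Our tools are
the renormalized operators of \cite{FG1} and a comparison of the Jantzen
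filtration with an adic filtration, as used by Gorelik \cite{Go} for generic
Verma modules. We then construct injective objects, which play the part of the
chiral differential operators in \cite{FG}.

\section{Reduction to depth zero}

\ssec{Notation}

Fix a maximal torus $H\subset G$, so that $\check\fh=\fh^*$. Connections are
written in terms of $\pa=t\,d/dt$, and $g\cdot\nabla$ denotes a gauge
transform. Let $u=t^{1/m}$ with $m$ sufficiently divisible. The Galois group
$\Gamma$ is generated by $\gamma:t^j\mapsto e^{2\pi ij}t^j$.

We use the following facts of formal reduction theory \cite{BV}. After
adjoining a root of $t$, every connection is equivalent to $\pa-Q+b$, where
$Q\in u^{-1}\check\fh[u^{-1}]$ and $b\in\check\fg[[u]]$ commutes with $Q$. The
{\em irregular type} $Q$ is unique up to $W$. For $s>0$, the irregular type of
$\pa-t^{-s}(x+O(u))$ is $x_{\on{ss}}t^{-s}$ plus less singular terms. A
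connection with values in a parabolic subalgebra has the irregular type of its
Levi quotient.

Fix the irregular type $Q$ of a local system on $\D^\times$. Then
$\gamma(Q)=w^{-1}Q$ for some $w\in W$. For a root $\alpha$, let $r_\alpha$ be
the order in $t$ of the pole of $\langle Q,\check\alpha\rangle$, with
$r_\alpha=0$ if this pairing vanishes. We assume that all $mr_\alpha$ are
even. Clearly
\begin{equation}\label{ultra}
r_\alpha\le\max_i r_{\beta_i}\quad\text{if $\alpha$ lies in the span of the
roots $\beta_i$.}
\end{equation}
Choose the positive roots so that each set $\{\alpha:r_\alpha<s\}$ is the root
system of a standard Levi subgroup. Let $M$ be the Levi subgroup with roots
$\{r_\alpha=0\}$. Its dual $\cM$ is the centralizer of $Q$.

We may take $w$ to preserve the positive roots of $M$. Lift it to
$\theta\in N_G(H)$ preserving a pinning of $\fm$. A power of $\theta$ lies in
the torus $(Z(M)^w)^\circ$, so after multiplying by an element of this torus
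we may assume $\theta^m=1$. Let $\gamma$ act on $\fg\pu$ by
$\on{Ad}\theta\otimes\gamma$. Write $\theta=\exp(2\pi iy)$ with $my$ a
cocharacter. The gauge transformation $t^y$ identifies the critical extension
of $\fg\pu^\Gamma$ with $\hg$ and does not affect the center. We use this
identification throughout.

Let $\fa$ be the extension of $\fm\pu^\Gamma$ at the critical level of $\fm$,
and $\fa_\pm$ its parts with positive and negative powers of $t$. Put
$\fm_0=\fm^\theta$. Write $\fh_0$, $\fn_0$, $W_0$, $\rho_0$ for the Cartan
subalgebra, maximal nilpotent subalgebra, Weyl group and Weyl vector of
$\fm_0$. We identify $\fh_0^*$ with $\check\fh^w$.

\ssec{Two categories}\label{cats}

Extend $Q$ by zero on the root spaces, and let $\psi(x)$ be the constant term
of $\langle Q,x\rangle$. The space
$$\fq=\bigoplus_{r_\alpha>0}t^{r_\alpha/2}\fg_\alpha$$
is stable under $\fm$ and $\Gamma$, and $\omega(x,y)=\psi([x,y])$ is an
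invariant symplectic form on it. For $0\le j<1$, let $\fq_j$ consist of the
$x\in\fq$ such that $t^jx$ is $\Gamma$-invariant. Choose a Lagrangian
$\fl\subset\fq_0$ stable under $\fh_0+\fn_0$, and put
$$\fk_+=\bigl(u\fm[[u]]\oplus u\fq[[u]]\bigr)^\Gamma,\qquad
\fj=\fn_0+\fl+\fk_+,$$
$$\varrho=\rho_0+\tfrac12\tr_\fl+\tfrac12\sum_{0<j<1}(\tfrac12-j)\tr_{\fq_j}.$$
By \eqref{ultra}, $\fj$ is a subalgebra and $\psi$ is a character of it.

Let $\CO_Q\subset\gmod$ be the category of modules on which $\fh_0$ is
semisimple and $\fj$, twisted by $-\psi$, is locally nilpotent. Let $\CO_\fa$
be the category of discrete $\fa$-modules on which $\fh_0$ is semisimple and
$\fn_0+\fa_+$ is locally nilpotent. Singular vectors in $\CO_\fa$ are the
weight vectors killed by $\fn_0+\fa_+$.

\ssec{Centers}

Let $\fz_G\subset\BV_\fg$ and $\fz_M\subset\BV_\fm$ be the centers of the
critical vacuum vertex algebras. By \cite{FF,F}, $\fz_M$ is the free
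differential algebra on the coordinates of the universal $\cM$-oper
$$\nabla_M=\pa+p_{-1}+v,\qquad v\in\can\otimes\fz_M.$$
Here $p_{\pm1}$ belong to a principal $\mathfrak{sl}_2$-triple and
$\can=\ker\ad p_1\subset\cm$. Define $\nabla_G$ in the same way. The Wakimoto
realization of $\BV_\fm$, with commuting Cartan field $b$, takes $\nabla_M$ to
the oper $\pa+p_{-1}-b$ \cite[Theorem 8.3.3]{F}.

Let $\cth\in N_{\cG}(\check H)$ be a lift of $w$ preserving the pinning of
$\cm$. It is unique up to $Z(\cM)$. In exponential coordinates the Wakimoto
realization commutes with $\theta$, so
\begin{equation}\label{equivar}
\gamma(\nabla_M-Q)=\cth^{-1}\cdot(\nabla_M-Q).
\end{equation}
An element $x$ of $\cM\pu$ or $\cm\pu$ is called $\Gamma$-invariant if
$\gamma(x)=\cth^{-1}x\cth$.

An $\cM$-oper $\pa+p_{-1}+v$ over $A\pu$ is {\em tame} if the polar
coefficients of $v$ are nilpotent. Let $\tOp$ be the ind-scheme of tame
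$\Gamma$-invariant opers. The modes of $\fz_M$ make each object of $\CO_\fa$ a
quasi-coherent sheaf on $\tOp$.

\begin{thm}\label{red}
There are a choice of $\cth$ with $\cth^m=1$, a morphism
$\iota:\tOp\to\Op(\D^\times)$ and an equivalence $\CO_Q\simeq\CO_\fa$ with the
following properties.
\begin{enumerate}
\item Singular vectors of weight $\nu-\varrho$ correspond to singular vectors
of weight $\nu-\rho_0$.
\item The center $\fZ_\fg$ acts through $\iota^*$.
\item For $\chi\in\tOp(A)$, the local system of $\iota(\chi)$ is the descent
of $\chi-Q$ by means of $\cth$.
\item The map $\iota$ is a bijection from $\tOp(A)$ to the set of opers over
$A\pt$ that have irregular type $Q$ at every geometric point of $\Spec A$.
\end{enumerate}
\end{thm}

Part (4) is proved in Sect.~\ref{part4}, and the rest in this section.

\ssec{Chiral algebras}

Let $\CA$ be a vertex algebra with translation operator $\pa$, containing
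$\C[u^{\pm1}]$ as a central subalgebra and carrying a compatible action of
$\Gamma$. Thus the field of $t^j$ is $t^je^{jz}$. Then $\CA^\Gamma$ is a chiral
algebra on $\mathbb G_m$, and by an $\CA$-module we mean a chiral module at
$t=0$ \cite[Sects.~3.6--3.7]{BD}. This is a vector space with operators $o(a)$,
linear in $a\in\CA^\Gamma$, such that $o(t^ka)$ kills any given vector for
$k\gg0$, and
$$o(\pa a)=0,\qquad o(t^k)=\delta_{k,0},\qquad[o(a),o(b)]=o(a_{(0)}b),$$
\begin{equation}\label{normal}
\sum_{k\ge-1}c_k\,o(a_{(k)}b)=\sum_{k\le0}o(t^ka)o(t^{-k}b)
+\sum_{k>0}o(t^{-k}b)o(t^ka),
\end{equation}
where $\sum c_kz^k=e^z/(e^z-1)$. Modules over $\BV_\fg[u^{\pm1}]$ and
$\BV_\fm[u^{\pm1}]$ are discrete modules over $\hg$ and $\fa$. The element
$xt^j$ acts as $o(t^jJ_x)$, where $J_x$ is the current of $x$.

Let $\CS$ be the vertex algebra with generators $\eta_x$, $x\in\fq$, and
brackets $[\eta_x{}_\lambda\eta_y]=\omega(x,y)$. For $a\in\fm$, let
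$\Theta_a\in\CS$ be the quadratic element with
$\Theta_{a(0)}\eta_x=\eta_{[a,x]}$. Let $\sF$ be the Fock module of
$\CS[u^{\pm1}]$ whose vacuum is killed by all positive modes and by
$o(\eta_x)$, $x\in\fl$.

Suppose $a,a^*$ are free fields with $a_{(0)}a^*=1$, and $t^ja$ is invariant
with $0\le j<1$. On a vector killed by $o(t^ja)$ and by all positive modes,
\eqref{normal} applied to $t^{-j}a^*$ and $t^ja$ gives
\begin{equation}\label{shift}
o(a^*_{(-1)}a)=\tfrac12-j.
\end{equation}
Hence the vacuum of $\sF$ has weight $\rho_0-\varrho$ under $o(\Theta)$.

Let $\CV\subset\BV_\fg[u^{\pm1}]$ be the subalgebra generated by $u$ and by
$$Y_a=J_a-\langle Q,a\rangle\quad(a\in\fm),\qquad
\xi_x=t^{r_\alpha/2}J_{e_\alpha}\quad(x=t^{r_\alpha/2}e_\alpha\in\fq).$$
By \eqref{ultra}, the brackets of these generators are $\C[u,\lambda]$-linear
combinations of the generators and $1$. So $\CV$ is free over $\C[u]$ with a
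PBW basis, and $[\xi_x{}_\lambda\xi_y]\equiv\omega(x,y)$ modulo $u$. Put
$\CW=\BV_\fm\otimes\CS[u]$. Both algebras are $\Gamma$-stable. Denote their
$u$-adic completions by $\wh\CV$ and $\wh\CW$. The center of $\wh\CW$ is
$B=\fz_M[[u]]$.

A {\em frame} is a pair $(\phi,g)$, consisting of a $\C[[u]]$-linear
isomorphism $\phi:\wh\CV\to\wh\CW$ and an element $g\in\cG(B[u^{-1}])$, such
that
$$\phi(Y_a)=J_a+\Theta_a,\qquad\phi(\xi_x)\equiv\eta_x\bmod u,\qquad
\phi(\nabla_G)=g\cdot(\nabla_M-Q).$$

\begin{prop}\label{darboux}
For a suitable $\cth$ with $\cth^m=1$, there is a frame such that $\phi$ is
$\Gamma$-equivariant and $\gamma(g)=g\cth$.
\end{prop}

\ssec{The Wakimoto frame}\label{wak}

We first construct a frame with no equivariance. The parabolic Wakimoto
realization \cite[Sect.~6.3]{F} maps $\BV_\fg$ to the tensor product of
$\BV_\fm$ with the free fields $a_\beta,a^*_\beta$, where $\beta>0$ and
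$r_\beta>0$. It preserves $\fh$-weights and conformal weights. In exponential
coordinates, with $a^*=\sum a^*_\beta e_\beta$, it has the form
\begin{equation}\label{wakform}
J_x\mapsto\sum_\beta P_\beta(a^*)a_\beta+\sum_\beta P'_\beta(a^*)\pa a_\beta^*
+J_{\on{pr}(e^{\ad a^*}x)}.
\end{equation}
The first sum is the vector field of $x$ on the big cell, and $\on{pr}$ is the
projection to $\fm$. For $x\in\fm$, weights force the second sum to vanish and
the last term to be $J_x$.

This homomorphism takes $\nabla_G$ to the oper $\mu(\nabla_M)$, where
$\mu(\nabla)=\nabla+\sum f_i$ and $f_i$ runs over the negative simple root
vectors of $\check\fg$ outside $\cm$. To see this, compose with the injective
Wakimoto realization of $\BV_\fm$. The result is a homogeneous homomorphism of
the form \eqref{wakform} for the Borel subgroup. There is only one such
homomorphism: the second sum vanishes on the Borel subalgebra, and on a
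negative simple root vector it is fixed by the bracket with the positive one.
So \cite[Theorem 8.3.3]{F} applies.

Put $\epsilon=\frac12\sum_{\alpha>0}r_\alpha\alpha$. Let $\eta_\beta$ be the
generator of $\CS$ attached to $t^{r_\beta/2}e_\beta$, and $\eta^*_\beta$ the
dual generator. Define $\phi$ by substituting in \eqref{wakform}
$$a_\beta\mapsto t^{-r_\beta/2}\eta_\beta,\qquad
a^*_\beta\mapsto t^{r_\beta/2}\eta_\beta^*,\qquad
J_a\mapsto J_a+\langle Q-\epsilon,a\rangle.$$
Since $a^*_{\beta(-1)}a_\beta\mapsto\eta^*_{\beta(-1)}\eta_\beta-r_\beta/2$, we
get $\phi(Y_a)=J_a+\Theta_a$.

Now let $r_\alpha>0$. We list the terms of
$\phi(t^{r_\alpha/2}J_{e_\alpha})$ with the power of $t$ that they carry.
\begin{itemize}
\item A term $a^*_{\beta_1}\cdots a^*_{\beta_k}a_\beta$ has
$\beta=\alpha+\sum\beta_i$. It carries the power
$\frac12(r_\alpha+\sum r_{\beta_i}-r_\beta)$, which is positive for $k>0$ by
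\eqref{ultra}.
\item Terms with $\pa a^*$, $J$ or $\epsilon$ carry positive powers.
\item A term $a^*_{\beta_1}\cdots a^*_{\beta_k}\langle
Q,[e_{\beta_1},[\ldots[e_{\beta_k},e_\alpha]]]\rangle$ vanishes unless
$-\beta_1=\alpha+\sum_{i>1}\beta_i$. Its lowest power is then
$\frac12(r_\alpha+\sum_{i>1}r_{\beta_i}-r_{\beta_1})$, which is positive for
$k>1$ and zero for $k=1$.
\end{itemize}
Thus $\phi(\CV)\subset\CW$. Modulo $u$, the element $\phi(\xi_x)$ equals
$\eta_x$ for $\alpha>0$, and is a multiple of $\eta^*_{-\alpha}$ for
$\alpha<0$. In the second case it also equals $\eta_x$, because $\phi$
preserves brackets. By PBW, $\phi$ is bijective modulo $u$, and hence on the
completions.

Finally, $\phi(\nabla_G)$ is the oper $\mu(\nabla_M-Q+\epsilon)$. On each
non-zero $Z(\cM)$-weight space of $\check\fg\otimes B[u^{-1}]$, the operator
$\ad(\nabla_M-Q+\epsilon)$ is invertible by a geometric series, since $Q$ has a
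pole there. So $\sum f_i$ can be gauged away along the central series of the
opposite unipotent radical. The term $\epsilon$ is removed by
$t^\epsilon\in Z(\cM)\pu$. This gives $g$.

\ssec{Proof of Proposition \ref{darboux}}\label{avg}

Let $\CG$ be the group of pairs $(\tau,h)$ of the following kind. The
$\C[[u]]$-linear automorphism $\tau$ of $\wh\CW$ fixes every $J_a+\Theta_a$.
The element $h\in\cM(B)$ satisfies $\tau(\nabla_M)=h\cdot\nabla_M$. Both are
congruent to $1$ modulo $u$. The group $\CG\times Z(\cM)$ acts freely on frames
by $(\phi,g)\mapsto(\tau\phi,\tau(g)hz)$.

We claim that the action is transitive. Two frames give
$\tau=\phi'\phi^{-1}$ and $h=\tau(g)^{-1}g'$ with
$h\cdot(\nabla_M-Q)=\tau(\nabla_M)-Q$. In a faithful representation of $\cG$
this reads
$$\pa h+(p_{-1}+\tau v)h-h(p_{-1}+v)=[Q,h].$$
On a non-zero eigenspace of $\ad Q$, the right side has a higher pole than the
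left unless the component of $h$ vanishes. So $h$ commutes with $Q$ and lies
in $\cM$.

Let $t^kh_0$ be the lowest term of $h$. Then
$(\pa+k+\ad(p_{-1}+v))h_0=0$ over $\fz_M$. If $h_0$ were not constant,
$\pa h_0$ would contain a derivative of $v$ occurring in no other term. So
$h_0$ is constant, commutes with $\can$, and satisfies $(k+\ad p_{-1})h_0=0$.
As $\ad p_{-1}$ is nilpotent, $k=0$. Thus $h\in\cM(B)$, and $h_0$ centralizes
$p_{\pm1}$, so $h_0\in Z(\cM)$. This proves the claim.

By \eqref{equivar}, the map
$(\phi,g)\mapsto(\gamma\phi\gamma^{-1},\gamma(g)\cth^{-1})$ acts on frames and
normalizes $\CG$. Multiplying $\cth$ by an element of $Z(\cM)$, we make it
preserve a given $\CG$-orbit. Its $m$-th power multiplies $g$ by
$\cth^{-m}\in Z(\cM)$, so $\cth^m=1$. Hence $\Gamma$ acts on a $\CG$-torsor,
and we need a fixed point.

A pair $(\tau,h)$ acts on $\wh\CW$, and by $h^{-1}\tau$ on $E\otimes B$ for
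every representation $E$ of $\cM$. The conditions defining $\CG$ say that these
operators preserve the vertex operations, the module and tensor structures,
the connection $\nabla_M$ and the elements $J_a+\Theta_a$. The logarithm is
therefore a derivation of these structures, and its rational multiples
exponentiate into $\CG$. So $\CG$ is complete for its congruence filtration,
with $\mathbb Q$-vector spaces as successive quotients. The group $\Gamma$ has
no $H^1$ with such coefficients, and successive approximation gives a fixed
point. \qed

\ssec{Proof of Theorem \ref{red}(1)--(3)}

Let $\CU$ be $\CV$ or $\CW$, and $\CM$ a $\CU[u^{-1}]$-module. Say that $o(a)$
has order $\ge d$ if $a\in(t^d\CU)^\Gamma$. Let $F_d\CM$ consist of the vectors
killed by all products of such operators of total order $>d$. Call $\CM$
{\em bounded} if $\CM=\bigcup F_d\CM$.

By \eqref{normal} and induction on the PBW length of $a$, an operator of order
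$\ge d$ acts on a given vector as a finite sum of products of modes of the
generators, of total order $\ge d$. Commutators of these modes do not lower the
order, so the modes of positive order can be moved to the right. It follows
that $\CM$ is bounded if and only if the positive modes of the generators act
locally nilpotently, and that $F_0\CM$ is their common kernel. For $\CU=\CV$
these modes are the operators $x-\psi(x)$, $x\in\fk_+$.

On a bounded module, $o$ extends by continuity to $\wh\CU[u^{-1}]^\Gamma$. The
defining relations persist, since each involves finitely many terms when
applied to a given vector. The filtration $F$ is unchanged. So the $\phi$ of
Proposition~\ref{darboux} identifies the two categories of bounded modules,
together with their filtrations.

Under this identification $a\in\fm_0$ acts as $o(J_a+\Theta_a)$, and $x\in\fl$
acts on $\on{gr}^F\CM$ as $o(\eta_x)$. A module over the Heisenberg algebra on
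which $\fl$ and the positive modes are locally nilpotent is canonically of the
form $\CN\otimes\sF$. So the objects of $\CO_Q$ are the modules
$\CN\otimes\sF$ with $\CN\in\CO_\fa$. Their singular vectors are the products
of singular vectors of $\CN$ with the vacuum. This proves (1).

A tame oper $\chi$ over $A\pu$ is the same as a $\C[[u]]$-linear differential
homomorphism $B\to A\pu$ whose image has poles of bounded order. Put
$\iota(\chi)=\chi(\phi(\nabla_G))$. Since $\phi$ is equivariant and $\theta$
acts trivially on $\fz_G$, this oper is defined over $A\pt$ when $\chi$ is
invariant. Then (2) holds by construction. Part (3) follows from
$\iota(\chi)=\chi(g)\cdot(\chi-Q)$ and $\gamma(\chi(g))=\chi(g)\cth$. \qed

\section{Opers with a given local system}

Call a series in $A\pu$ {\em small} if its coefficients in degrees $\le0$ are
nilpotent. For a $\frac1m\Z$-graded space $\sU$ with finite-dimensional
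components, let $\wh\sU(A)$ be the set of small series $\sum y_n$ with
$y_n\in\sU_n\otimes A$. The grading gives an action of loop rotations on
$\wh\sU$.

\begin{lem}\label{ift}
\hfill
\begin{enumerate}
\item Let $f$ be a polynomial map of $\C^\ell$, \'etale at $0$, and $f'$ an
$\ell$-tuple of differential polynomials over $\C[u]$. Then
$y\mapsto f(y)-f(0)+uf'(y)$ is a bijection on $\ell$-tuples of small series.
\item A morphism $\wh\sU\to\wh\sU'$ that preserves $0$, commutes with loop
rotations and has bijective linear part is an isomorphism.
\end{enumerate}
\end{lem}

\begin{proof}
Any finite set of small series lies in $uR$, where
$R=\sum_{k\ge0}u^{-kN}\mathfrak i^k[[u]]$ for some $N$ and some nilpotent ideal
$\mathfrak i\subset A$. The ring $R$ is $u$-adically complete. It is stable
under $\pa$ and under taking homogeneous components. In (2), the component of
degree $n$ of the map is a sum of monomials in the $y_{n_i}$ with $\sum n_i=n$.
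So in both cases the map is an invertible linear map plus a remainder that
preserves $uR$ and improves congruences modulo $u^kR$ to congruences modulo
$u^{k+1}R$. Apply the contraction principle.
\end{proof}

\ssec{Proof of Theorem \ref{red}(4)}\label{part4}

It suffices to prove the statement over $A\pu$ and take $\Gamma$-invariants.
Our frame differs from the Wakimoto frame by an automorphism of $B$, which
permutes tame opers, as does the shift by $\epsilon$. So we must show that
$\chi\mapsto\mu(\chi-Q)$ is a bijection from tame $\cM$-opers to $\cG$-opers of
irregular type $Q$. We allow reductive groups and use induction on the number
of terms of $Q$.

Let $v_j$ be the canonical coordinates of an oper, and $d_j$ the degrees of the
corresponding invariant polynomials. Over a field, put
$s=\max_j(-\on{ord}_tv_j/d_j)$. If $s>0$, a gauge transformation by a power of
$t^\rho$ gives a connection with a pole of order $s$. Its leading coefficient
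is the non-zero point $(t^{sd_j}v_j)|_{u=0}$ of the Kostant slice, which is not
nilpotent. So this point determines the leading term of the irregular type. In
particular, the irregular type is zero exactly when $s\le0$. This settles the
case $Q=0$.

Let $Xt^{-r}$ be the leading term of $Q$, and $\check L$ the centralizer of
$X$, a standard Levi subgroup. Put $\hat v_j=t^{rd_j}v_j$, for both
$\check L$ and $\cG$. The coordinates of $\mu(\chi_L-Xt^{-r})$ are homogeneous
differential polynomials in those of $\chi_L$ and in $Xt^{-r}$, with $\pa$ of
degree one. Therefore
$$\hat v^G=f(\hat v^L)+t^rf'(\hat v^L),$$
where $f:\check\fh/W_L\to\check\fh/W$ is induced by $y\mapsto y-X$. The map $f$
is \'etale at $0$, because $W_L$ is the stabilizer of $X$. By
Lemma~\ref{ift}(1), $\hat v^L\mapsto\hat v^G-f(0)$ is a bijection on small
tuples.

By the previous paragraph but one, this is a bijection from $\check L$-opers
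whose irregular type has a pole of order $<r$ to $\cG$-opers whose irregular
type has leading term $Xt^{-r}$. It adds $Xt^{-r}$ to the irregular type, so
type $Q$ corresponds to type $Q-Xt^{-r}$. Now apply the induction hypothesis to
$\check L$. \qed

\ssec{The formal schemes $Z_\nu$}

Let $\fL=\cm[u^{\pm1}]^\Gamma$, $\fV=\can[u^{\pm1}]^\Gamma$ and
$\fh_n=(t^n\fh)^\Gamma$. For $\nu\in\fh_0^*$, let
$\nabla_\nu=\pa+p_{-1}+v_0(\nu)$ be the canonical form of $\pa+p_{-1}-\nu$. The
map $v_0$ identifies $\fh_0^*/W_0$ with $\fV_0$.

Suppose $\nu$ is regular for $W_0$. Then $\nabla_\nu$ is conjugate to $\pa-\nu$
under $\cM^{\cth}$, so $d=\ad\nabla_\nu$ is a semisimple graded operator on
$\fL$. Since $\cm=\can\oplus[p_{-1},\cm]$, induction on the principal grading
gives $\fL=\fV+d\fL$. The decomposition
$\check{\mathfrak b}_M=\can\oplus[p_{-1},\check\fn_M]$ gives
$\dim\fV_n=\dim\fh_n$. Thus $\fV'=\fV\cap d\fL$ satisfies
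\begin{equation}\label{dims}
\dim\fV'_n=\dim\fh_n-\dim\ker(d|_{\fL_n}),\qquad\fV_0'=0.
\end{equation}

By Lemma~\ref{ift}(2), for $y\in\wh\fL(A)$ there are unique small $x$ in the
image of $d$ and $h(y)$ in its kernel such that
$$\nabla_\nu+y=e^x\cdot(\nabla_\nu+h(y)).$$
Let $Z_\nu\subset\tOp$ consist of the opers $\nabla_\nu+y$ with $y\in\wh\fV$
and $h(y)=0$.

\begin{lem}\label{leaf}
Let $y\in\wh\fV(A)$. If $\nabla_\nu+y$ lies in $Z_\nu$, it is equivalent to
$\nabla_\nu$ by a $\Gamma$-invariant gauge transformation. Conversely, it lies
in $Z_\nu$ if, in a faithful representation, it is isomorphic over $A\pu$ to
$\pa-\nu'$ for some $\nu'\in\check\fh$.
\end{lem}

\begin{proof}
The first assertion is clear. For the second, note that $h=h(y)$ commutes with
$\nabla_\nu$. It is a nilpotent matrix, since modulo nilpotents of $A$ it lies
in the sum of the eigenspaces of $\ad(p_{-1}+v_0)$ with negative eigenvalues.
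An isomorphism is an invertible matrix $g$ with $d'g=-hg$, where
$d'g=\pa g+(p_{-1}+v_0)g+g\nu'$. The operator $d'$ is semisimple in each degree
and commutes with multiplication by $h$. Since a power of $d'$ kills $g$, we
get $d'g=0$, and so $h=0$.
\end{proof}

Choose a graded projection $\fV\to\fV'$. Together with $h$, it gives an
isomorphism $\wh\fV\simeq\wh{\fV'}\times\wh{\ker d}$, by Lemma~\ref{ift}(2).
Hence $Z_\nu\simeq\wh{\fV'}$.

Let $\fz^{\on{RS}}$ be the polynomial algebra of functions on the locus where
$y_n=0$ for $n\le0$. By homogeneity, the intersection of this locus with
$Z_\nu$ is $(Z_\nu)_{\on{red}}$. Its algebra of functions is
$$\fz^\nu=\fz^{\on{RS}}/I=\C[x_1,x_2,\ldots],$$
where the $x_j$ are homogeneous linear coordinates on $\fV'_{>0}$.

\ssec{Hamiltonian flows}\label{flows}

Let $\kappa_0$ be the restriction to $\fm$ of the Killing form of $\fg$, and
deform the critical level by $\hbar\kappa_0$. This does not change the
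underlying space of $\BV_\fm$. A homogeneous linear coordinate on $\fV$ has the
form $o(z)$ with $z\in\fz_M[u^{\pm1}]^\Gamma$; we denote it by $z$ as well.
Then
$$\sD_z=\hbar^{-1}z_{(0)}\big|_{\hbar=0}$$
is a $\Gamma$-invariant derivation of $\BV_\fm[u^{\pm1}]$. As $z$ is
$\fm$-invariant, $\sD_zJ_a$ is a total derivative.

On the center, these derivations give the Drinfeld--Sokolov Poisson structure
\cite[Theorem 8.3.1]{F}, \cite[Sects.~4--5]{FG2}. That is, up to sign,
$\sD_z$ is the vector field $\nabla\mapsto[\nabla,x]$, where $x$ is determined
by two conditions: $[\nabla,x]$ takes values in $\can$, and the pairing of $x$
with $\can$-valued series is $z$. The solution $x$ is a differential
polynomial, and is $\Gamma$-invariant by uniqueness. So the same description
holds on $\tOp$. It has two consequences.

First, $\sD_z$ and its nilpotent exponentials preserve gauge classes. By
Lemma~\ref{leaf}, they preserve $Z_\nu$.

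Second, the Poisson bivector at $\nabla_\nu$ has image $\fV\cap d\fL=\fV'$.
Being skew and homogeneous, it identifies $(\fV'_n)^*$ with $\fV'_{-n}$.

Introduce nilpotent parameters $s_j$ of degree $-\deg x_j$, almost all zero,
and put $\alpha_s=\exp(\sum s_j\sD_{x_j})$. By these two facts and
Lemma~\ref{ift}(2), the map $(\chi,s)\mapsto\chi\circ\alpha_s$ is an
isomorphism
\begin{equation}\label{product}
\Spec\fz^\nu\times\on{Spf}\C[[s_1,s_2,\ldots]]\simeq Z_\nu.
\end{equation}

\ssec{Decomposition of $\Op^\sigma$}\label{decomp}

Call $\nu\in\fh_0^*$ {\em dominant} if
$\langle\nu,\check\beta\rangle\notin\Z_{\le0}$ for every positive root $\beta$
of $\fm_0$. Dominant weights are regular, and every regular $W_0$-orbit
contains one. Let $\sigma(Q,\nu)$ be the descent of $\pa-Q-\nu$ by means of
$\cth$.

Let $\sigma$ be semisimple of irregular type $Q$. Form $\Lambda^+_\sigma$ by
choosing one dominant element in each $W_0$-orbit of regular $\nu$ with
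$\sigma(Q,\nu)\simeq\sigma$. Our results hold for any such choice.

\begin{prop}\label{components}
The map $\iota$ identifies $\bigsqcup_{\nu\in\Lambda^+_\sigma}Z_\nu$ with
$\Op^\sigma$.
\end{prop}

\begin{proof}
By Theorem~\ref{red}(3) and Lemma~\ref{leaf}, $\iota$ maps these $Z_\nu$ into
$\Op^\sigma$. By Theorem~\ref{red}(4), it is injective, and any point of
$\Op^\sigma(A)$ is $\iota(\chi)$ for some $\chi\in\tOp(A)$.

Over $\C\pu$ we have $\sigma\simeq\pa-Q-\nu'$ for some $\nu'\in\check\fh$. So
$\chi-Q$ becomes isomorphic to $\pa-Q-\nu'$ after a faithfully flat extension
of $A$. By the comparison of poles in Sect.~\ref{avg}, the isomorphism commutes
with $Q$. It therefore identifies $\chi$ with $\pa-\nu'$.

At a geometric point, the residue $p_{-1}+v_0$ of $\chi$ is the operator
induced by the connection on $\Lambda/u\Lambda$, for a stable lattice
$\Lambda$. So it is semisimple, with eigenvalues in $\C$. Thus $v_0$ maps
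$\Spec A$ to closed points of $\fV_0$, and is locally constant modulo
nilpotents. Its values are $v_0(\nu)$ with $\nu$ regular, since the residue is
regular semisimple. By Lemma~\ref{leaf}, $\chi$ lies locally in $Z_\nu$, and
then $\sigma(Q,\nu)\simeq\sigma$.
\end{proof}

\section{The category of spherical modules}

Fix a dominant $\nu$. Let $\CC_\nu\subset\CO_\fa$ consist of the modules in all
of whose subquotients every singular vector has weight $\nu-\rho_0$. This
subcategory is closed under subquotients, extensions and unions in $\CO_\fa$.

\begin{thm}\label{zero}
There is an equivalence $\QCoh(Z_\nu)\simeq\CC_\nu$, linear over the algebra
of functions on $\tOp$.
\end{thm}

\ssec{Strategy of the proof}

Let $V$ be the simple $\fm_0$-module of highest weight $\nu-\rho_0$. Let $\BV$
be the $\fa$-module induced from $V$, with $\fa_+$ acting on $V$ by zero. We
grade it so that $xt^{-n}$ has degree $n$. A coordinate on $\fV_n$ then also
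has degree $n$, so coordinates of negative degree kill $\BV$.

On a highest weight module of weight $\nu'-\rho_0$, the coordinates of degree
zero act by $v_0(\nu')$. To check this, let $\fa$ act on the Fock module of the
twisted Wakimoto realization of $\fm$, with $b=\nu'$. Choose the vacuum to be
killed by the positive modes and by the zero modes of the $a_\beta$. It is a
singular vector, and the center acts through $\pa+p_{-1}-\nu'$. By
\eqref{shift} its weight is $\nu'-\rho_0$, because the contributions of $j$ and
$1-j$ cancel for $0<j<1$. The claim follows, since central elements of degree
zero act on a Verma module by scalars.

Thus $\BV$ is a $\fz^{\on{RS}}$-module. Let $\fp\subset\fz^{\on{RS}}$ be the
augmentation ideal, and $\BL=\BV/\fp\BV$. We first prove the following
statement, and then spread $\BV$ over $Z_\nu$ using the flows $\alpha_s$.

\begin{prop}\label{weyl}
The ideal $I$ kills $\BV$, and $\BV$ is free over $\fz^\nu$. For every
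$\fz^\nu$-module $\CL$ we have
$(\BV\otimes_{\fz^\nu}\CL)^{\fa_+}=V\otimes\CL$, and every submodule of
$\BV\otimes_{\fz^\nu}\CL$ has the form $\BV\otimes_{\fz^\nu}\CL'$.
\end{prop}

\ssec{Computation of characters}

Characters record the $\fh_0$-weight and the degree, the latter by powers of
$q$. Let $\BV_\hbar$ and $\BV_\hbar^\vee$ be the graded modules induced and
coinduced from $V$ at the deformed level, and
$S:\BV_\hbar\to\BV_\hbar^\vee$ the canonical map. The Jantzen filtration
$J^k\subset\BV$ is the reduction of $S^{-1}(\hbar^k\BV^\vee_\hbar)$. We claim
that
\begin{equation}\label{jantzen}
\sum_{k\ge1}\ch J^k=E\cdot\ch\BV,\qquad
E=\sum_j\frac{q^{\deg x_j}}{1-q^{\deg x_j}}.
\end{equation}

The left side records the orders of vanishing of $\det S$ on the weight
spaces. It makes sense, and is additive, when $V$ is replaced by any object of
the category $\CO$ of $\fm_0$. Consider first the Verma module $M(\nu')$ of
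highest weight $\nu'-\rho_0$.

The Kac--Kazhdan formula \cite{KK} expresses $\det S$ at depth $\eta$ as a
product over $k\ge1$ and roots $\beta$ of $\fa_+$, counted with multiplicity.
Each factor is raised to the value of the partition function at $\eta-k\beta$.
The factor is $\hbar$ for imaginary $\beta$, including those from the center of
$\fm$. For real $\beta$ it is $\langle\nu',\check\beta\rangle-k+c_\beta\hbar$,
where $c_\beta\ne0$ and $\check\beta$ is the coroot of the finite part of
$\beta$. The roots of $\fm_0$ do not occur: their factors make up the
determinant of the Shapovalov form of $M(\nu')$ itself.

Write $|\beta|$ for the power of $t$ in $\beta$, and put
$E_0=\sum_{n>0}\dim\fh_n\,q^n/(1-q^n)$. The sum for $M(\nu')$ is then
$$E_0\cdot\ch\Ind M(\nu')+\sum_{\langle\nu',\check\beta\rangle\in\Z_{>0}}
q^{\langle\nu',\check\beta\rangle|\beta|}\,\ch\Ind M(s_\beta\nu').$$
Since $\nu$ is dominant, $[V]=\sum_{y\in W_\nu}\det(y)[M(y\nu)]$, where $W_\nu$
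is the integral Weyl group \cite{Ja}. Since $\theta$ is pinned, the finite part
of a real root is a root of $\fm_0$ or twice such a root. So every $s_\beta$
that occurs lies in $W_\nu$. The alternating sum is therefore
$(E_0-E_1)\ch\BV$, where
$$E_1=\sum_{\langle\nu,\check\beta\rangle\in\Z_{>0}}
q^{\langle\nu,\check\beta\rangle|\beta|}.$$

By \eqref{dims}, it remains to show that
$E_1=\sum_{n>0}\dim\ker(d|_{\fL_n})\,q^n/(1-q^n)$. Up to conjugation, $d$ acts
on $t^n\cm_{\check\alpha}$ by $n-\langle\nu,\check\alpha\rangle$. We compare
the two sides on each $w$-orbit of roots $\alpha$ of $\fm$, writing
$c=\langle\nu,\check\alpha\rangle$. There are two cases.

\smallskip
(a) The orbit has size $k$ and occurs in degrees $\frac1k\Z$, in both $\fa$ and
$\fL$, and $\langle\nu,\check\beta\rangle=kc$. Both sides receive $q^c/(1-q^c)$
if $kc\in\Z_{>0}$, and nothing otherwise.

\smallskip
(b) The orbit has size $2k$, and $\alpha+w^k\alpha$ is a root. This happens in
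factors of type $A_{2l}$. We treat the orbit together with that of
$\alpha+w^k\alpha$. The two occur in degrees $\frac1{2k}\Z$ and
$\frac1k(\Z+\frac12)$, and $\langle\nu,\check\beta\rangle$ equals $4kc$ and
$2kc$ respectively. If $4kc$ is a positive odd integer, both sides receive
$q^{2c}/(1-q^{2c})$. If it is a positive even integer, $E_1$ receives
$\sum_{j\ge1}q^{2cj}+\sum_{j\ \mathrm{odd}}q^{cj}=q^c/(1-q^c)$, and so does the
other side. Otherwise both receive nothing.

\smallskip
This proves \eqref{jantzen}.

\ssec{Proof of Proposition \ref{weyl}}

We first show that $\bar\BV=\BV/I\BV$ is free over $\fz^\nu$. By
Sect.~\ref{flows}, there are coordinates $z_j$ of degree $-\deg x_j$ with
$(\sD_{z_j}x_k)(\nabla_\nu)=\delta_{jk}$. The field $\sD_{z_j}$ is tangent to
$Z_\nu$. It is tangent to $\Spec\fz^{\on{RS}}$ because it has negative degree.
So it preserves $I$.

Since $z_j$ kills $\BV$, its action on $\BV_\hbar$ is divisible by $\hbar$. The
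quotient gives an operator $\bar z_j$ on $\BV$ with $[\bar z_j,f]=\sD_{z_j}f$
for $f\in\fz^{\on{RS}}$. It descends to $\bar\BV$. The surjection
$\C[x_1,x_2,\ldots]\otimes\BL\to\on{gr}_\fp\bar\BV$ intertwines $\pa/\pa x_j$
with $\bar z_j$. Its kernel is graded by polynomial degree, stable under all
$\pa/\pa x_j$, and zero in degree zero. So the kernel vanishes and $\bar\BV$ is
free. In particular,
$$\sum_{k\ge1}\ch\fp^k\bar\BV=E\cdot\ch\bar\BV.$$

A central element of positive degree kills $\BV_0^\vee$, because a map into a
coinduced module is determined by its projection to the top component. Its
action on $\BV^\vee_\hbar$ is thus divisible by $\hbar$, and so
$\fp^k\BV\subset J^k$. Counting the term $k=1$ exactly, we get the
coefficientwise inequality
$$E\cdot\ch\BV\ge E\cdot\ch\bar\BV+\ch I\BV+\ch(J^1/\fp\BV)$$
from \eqref{jantzen}. That is, $E\cdot\ch I\BV\ge\ch I\BV+\ch(J^1/\fp\BV)$. The
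series $E$ has no constant term, so looking at the lowest power of $q$ gives
$I\BV=0$. Then $J^1=\fp\BV$ as well.

Hence $\BL$ embeds in $\BV_0^\vee$, and $\BL^{\fa_+}=V$. A graded splitting
identifies $\BV\otimes_{\fz^\nu}\CL$ with $\BL\otimes\CL$. The action of $\fa_+$
is its action on $\BL$, plus terms that lower the degree in $\BL$ further. So
the top component of an invariant vector lies in $V\otimes\CL$, which gives the
formula for invariants.

Finally, let $\CN$ be a submodule. It is stable under the center, so
$\CN^{\fa_+}=V\otimes\CL'$ for a submodule $\CL'\subset\CL$. The image of $\CN$
in $\BV\otimes_{\fz^\nu}(\CL/\CL')$ has no invariants, and so is zero. \qed

\ssec{The functor $\Phi$}

By the proposition, the modules $\BV\otimes_{\fz^\nu}\CL$ lie in $\CC_\nu$.
Conversely, a singular vector in an object of $\CC_\nu$ generates a copy of $V$
under $\fm_0$, and so generates a quotient of $\BV$ under $\fa$. Therefore
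every $\CN\in\CC_\nu$ has a transfinite filtration with subquotients
$\BV\otimes_{\fz^\nu}\CL$.

The module $V$ has no self-extensions in the category $\CO$. So
$\CN^{\fa_+}=V\otimes\CL_\CN$, where $\CL_\CN=\Hom(\BV,\CN)$ is a
$\fz^\nu$-module. We have
\begin{equation}\label{adj}
\Hom(\BV\otimes_{\fz^\nu}\CL,\CN)=\Hom_{\fz^\nu}(\CL,\CL_\CN).
\end{equation}

By \eqref{product}, an object $\CL\in\QCoh(Z_\nu)$ is a discrete module over
$\fz^\nu[[s_1,s_2,\ldots]]$. Put
$$\Phi(\CL)=\BV\otimes_{\fz^\nu}\CL,\qquad\text{with $a$ acting by }
o(\alpha_s(a)).$$
This functor is exact, preserves colimits and is linear over the center. The
action of $\fm_0$ is unchanged, since $\sD_zJ_a$ is a total derivative.
Filtering by powers of the $s_j$ shows that $\Phi(\CL)\in\CC_\nu$. The center
acts on $\Phi(\CL)\simeq\BL\otimes\CL$ through $\CL$. So $\CL_{\Phi(\CL)}$ is
the submodule of $\CL$ killed by all $s_j$.

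For a $\fz^\nu$-module $\CE$, put $\CE^+=\CE\otimes\C[s_1,s_2,\ldots]^*$, using
the graded dual. The functor $\CE\mapsto\CE^+$ is right adjoint to the
forgetful functor on $\QCoh(Z_\nu)$. So $\CE^+$ is injective when $\CE$ is, and
every sheaf embeds in such an object.

\begin{lem}\label{inj}
If $\CE$ is injective, then $\Phi(\CE^+)$ is injective in $\CC_\nu$.
\end{lem}

\begin{proof}
Let $\CT=\Phi((\fz^\nu)^+)$. It is a graded module with
$\CT^{\fa_+}=V\otimes\fz^\nu$. A graded $\fz^\nu$-linear projection onto the
invariants induces a map of $\fa_+$-modules
$$\CT\to U(\fa_+)^*\otimes V\otimes\fz^\nu.$$
It is injective, because it is injective on invariants. The graded dual of
$\C[s_1,s_2,\ldots]$ has the same character as $\fz^\nu$, so both sides have
character $\ch\BV\cdot\ch\fz^\nu$. Hence the map is bijective. Tensoring with
$\CE$, we see that $\Phi(\CE^+)$ is cofree over $\fa_+$.

By Zorn's lemma, it suffices to split an extension
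$$0\to\Phi(\CE^+)\to\CN\to\BV\otimes_{\fz^\nu}\CL\to0$$
in $\CC_\nu$. By cofreeness, taking $\fa_+$-invariants gives an exact sequence
$0\to\CE\to\CL_\CN\to\CL\to0$. This splits since $\CE$ is injective, and
\eqref{adj} gives the required section.
\end{proof}

\ssec{Proof of Theorem \ref{zero}}

For injective $\CE$, consider the map
$$\Hom(\CL,\CE^+)\to\Hom(\Phi(\CL),\Phi(\CE^+)).$$
Both sides are exact in $\CL$ and turn colimits into limits. By \eqref{adj},
the map is bijective when the $s_j$ kill $\CL$. By d\'evissage, it is always
bijective. Every sheaf is the kernel of a map between two objects $\CE^+$, so
$\Phi$ is fully faithful.

Given $\CN\in\CC_\nu$, embed $\CL_\CN$ in an injective module $\CE$. The map
$\BV\otimes_{\fz^\nu}\CL_\CN\to\CN$ is bijective on invariants, hence
injective. By Lemma~\ref{inj}, the embedding of its source in $\Phi(\CE^+)$
extends to $\CN$. The extension is injective, since it is injective on
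invariants. Repeating this for the cokernel exhibits $\CN$ as the kernel of a
map between objects in the image of $\Phi$. As $\Phi$ is exact and fully
faithful, $\CN$ is in its image. \qed

\ssec{Completion of the proof of the Main Theorem}

By Theorem~\ref{red}(1), $\sigma$-spherical modules correspond to the objects
$\CN\in\CO_\fa$ whose subquotients have singular vectors only of weights
$\nu-\rho_0$, $\nu\in\Lambda^+_\sigma$. The set $\Lambda_\sigma^+$ meets each
$W_0$-orbit at most once. So each such singular vector generates a simple
$\fm_0$-module, and $\CN$ has a transfinite filtration by quotients of the
corresponding modules $\BV$.

The coordinates of degree zero therefore act locally finitely on $\CN$, with
generalized eigenvalues $v_0(\nu)$. These are distinct for distinct $\nu$, so
$\CN$ is canonically a direct sum of objects of the categories $\CC_\nu$. By
Theorem~\ref{zero} and Proposition~\ref{components}, the category of
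$\sigma$-spherical modules is
$$\prod_{\nu\in\Lambda^+_\sigma}\CC_\nu\simeq
\prod_{\nu\in\Lambda^+_\sigma}\QCoh(Z_\nu)\simeq\QCoh(\Op^\sigma).$$
The equivalence is $\fZ_\fg$-linear by Theorem~\ref{red}(2). \qed

\ssec{Harish-Chandra modules}

Suppose that $\fl$ is stable under $\fm_0$. This is automatic when $Q$ is
regular, that is, $\fm=\fh$. When $w=1$ and $\theta=1$, it is achieved by
taking positive root spaces. Let $K\subset G\pt$ be the connected subgroup with
Lie algebra $\fk=\fm_0+\fl+\fk_+$. Extend a character $\lambda$ of $\fm_0$ by
zero to $\fk$. Let $\gmod^{K,\psi+\lambda}$ be the category of modules on which
the action of $\fk$, twisted by $-\psi-\lambda$, integrates to $K$.

\begin{cor}\label{HC}
For $\sigma=\sigma(Q,\lambda+\varrho)$, there is a $\fZ_\fg$-linear equivalence
$$\gmod^{K,\psi+\lambda}\simeq\QCoh(\Op^\sigma).$$
\end{cor}

\begin{proof}
Let $X$ be the character lattice of $(H^w)^\circ$, and $X^+$ its dominant cone.
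The local system $\sigma(Q,\nu)$ is classified by the $\cM$-conjugacy class of
$\cth e^{2\pi i\nu}$. By \cite[Lemma 6.5]{Bo}, two such elements are conjugate
exactly when $\nu'\in W_0\nu+X$. Since $\varrho-\rho_0$ is a character of
$\fm_0$, we get $\Lambda^+_\sigma=\lambda+\varrho+X^+$.

So $\sigma$-spherical modules are the objects of $\CO_Q$ whose subquotients
have singular vectors only of weights in $\lambda+X^+$. Integrable modules
have this property. Conversely, in a module with this property every singular
vector generates a finite-dimensional $\fm_0$-module. The module therefore has
a filtration with integrable subquotients. Since $\fh_0$ acts semisimply, it is
integrable.
\end{proof}

For $Q=0$ and $\lambda=0$ we have $K=G[[t]]$ and $\varrho=\rho$. The local
system $\sigma(0,\rho)$ is trivial because $\cG$ is adjoint, and the corollary
becomes \eqref{old}.

\end{document}
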